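\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\G{\mathcal G}
\def\O{\mathcal O}
\def\Z{\mathcal Z}
\def\div{\mathrm{div}\,}
\def\curl{\mathrm{curl}\,}

\begin{document}
\title{Fast rotating Navier-Stokes equations\\ in domains with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A viscous fluid filling a spinning container is the basic model in the theory of rotating flows (see the book of Greenspan \cite{Gr}). In the frame of the container $Q\subset\R^3$, with the viscosity normalized to $1$, the velocity $u$ and the pressure $p$ satisfy
\begin{equation*}
(NS_\Omega)\quad
\begin{cases}
\partial_tu+u\cdot\nabla u-\Delta u+\Omega\, b\times u=-\nabla p&\text{in }Q,\ t>0,\\
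\div u=0&\text{in }Q,\ t>0,\\
u|_{\partial Q}=0,\qquad u|_{t=0}=u_0 .
\end{cases}
\end{equation*}
Here the unit vector $b$ is the direction of the axis and $\Omega\ge1$ measures the speed of rotation. The Coriolis force does no work, so Leray solutions exist for every $\Omega$. We ask whether fast rotation makes them regular for all time, however large $u_0$ is.

Without walls, the answer is known to be positive. Babin, Mahalov and Nicolaenko \cite{BMN} treated the torus by analysing resonances. Chemin, Desjardins, Gallagher and Grenier \cite{CDGG06} treated the whole space by Strichartz estimates, and Iwabuchi and Takada \cite{IT} gave a threshold for $\Omega$ which is polynomial in the size of the data. Gallay and Roussier-Michon \cite{GR} considered a layer with periodic conditions. For anisotropic viscosities, see \cite{CDGG00,Pa} and the recent work of Feng, Wang and Wu \cite{FWW}. All these proofs use the fact that the Coriolis operator commutes with derivatives.

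With no-slip walls, this is no longer true. Layers of thickness $\Omega^{-1/2}$ appear, and successive reflections can focus the waves on attractors (see \cite{CS,DWZ} for the closely related internal waves). The available results are of another kind. Grenier and Masmoudi \cite{GM}, and then the authors of \cite{CDGG02}, proved the convergence of \emph{weak} solutions between two plates. Bresch, Desjardins and G\'erard-Varet \cite{BDG} did so in a cylinder, under geometric and spectral assumptions, and Chemin, Fanelli and Gallagher \cite{CFG} over a topography, for well-prepared data. Strong solutions have been constructed locally in time \cite{GIMMS}, or near stable Ekman profiles \cite{Ko,Ro}. We know of no published result giving global regularity for arbitrary large data, even in a half-space or between two plates.

Our starting point is the work of Paicu and Raugel \cite{PR} on non-rotating fluids without vertical viscosity in a cylinder. They showed that a \emph{single} derivative, which is tangent to the wall and commutes with the equations, suffices to control the nonlinear term. One applies two-dimensional inequalities on each cross-section, and a one-dimensional inequality in the remaining variable. If this derivative comes from a symmetry which preserves $b$, the resulting estimates do not see $\Omega$ at all.

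\medskip
In this paper, we answer the above question in the following domains, where $\T=\R/2\pi\mathbb Z$.
\begin{itemize}
\item[(A)] \emph{Rings.} Here $b=e_3$ and $Q=\{(z,r)\in\Sigma\}$ in cylindrical coordinates, where $\Sigma$ is any smooth bounded plane domain whose closure lies in $\{r>0\}$.
\item[(A$'$)] \emph{The annular tank.} The same, with $\Sigma=(0,h)\times(r_1,r_2)$ and $r_1>0$.
\item[(B)] \emph{Ducts.} Here $Q=\Sigma\times\R$ and $b\ne\pm e_3$, where $\Sigma$ is a strip, a half-plane, or a smooth plane domain with compact boundary. After a choice of coordinates, this includes the half-space and the layer between two plates, for every direction of the axis.
\item[(C)] \emph{Vertical cylinders.} Here $b=e_3$ and $Q=\Sigma\times\T$, where $\Sigma$ is smooth and bounded. In this case, we allow any vertical viscosity $\nu\in[0,1]$.
\end{itemize}
In the cases (A) and (B), we show that the strong solution is global as soon as
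$$\Omega\ge C(1+\|u_0\|_{H^1})^{216}$$
(Theorem \ref{Tsmooth}). No preparation of the data is needed, and no assumption is made on resonances or attractors. In the cases (A$'$) and (C), we prove global regularity for large $\Omega$ without an explicit threshold (Theorems \ref{Ttank} and \ref{Tcyl}). The last result contains the system of \cite{PR} with the Coriolis force added. We do not treat containers without symmetry, nor no-slip containers of revolution which meet the axis.

\medskip
Let us describe the strategy. The derivative along the symmetry reduces the problem to showing that the solution of the \emph{linear} system is small in $L^4(\R_+\times Q)$. We prove this without constructing any boundary layer. Because of the no-slip condition, the vorticity can be extended by zero and cut off at distance $\Omega^{-1/2}$ from the wall. At frequencies much smaller than $\Omega^{1/2}$, it then behaves as a free wave during many periods, and so it disperses. On the other hand, the viscosity prevents the tangential frequencies from growing beyond $\Omega^{1/3}$. Since $1/3<1/2$, the two arguments together cover all frequencies.

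Besides the idea of \cite{PR}, we borrow the dispersion of inertial waves from \cite{CDGG06} and the summation over short time intervals from Burq, G\'erard and Tzvetkov \cite{BGT}. Tangential vector fields are a standard tool near a wall (see \cite{MR}). The damping of fast waves by viscous walls appears in \cite{Gr,DGLM}, and a related abstract mechanism in \cite{CKRZ}.

Section 2 contains the notation and the auxiliary estimates. In Section 3, we prove global existence under a smallness condition on the linear flow. Section 4 deals with general data in the cases (A) and (B), and Section 5 with the cases (A$'$) and (C).

\section{Preliminaries and auxiliary results}

In the cases (A) and (A$'$), we set $y=(z,r)$ and $s=\theta$, and we use the direct frame $(e_z,e_r,e_\theta)$. In the cases (B) and (C), we set $y=(x_1,x_2)$ and $s=x_3$, and we use the canonical frame. If $u$ is a vector field, the capital letter $U(y,s)$ denotes its components, extended by zero to $y\in\R^2$. The measures $dx$ and $dy\,ds$ are equivalent on $Q$, and $|\nabla_yU|\le|\nabla u|$. Mixed norms such as $L^p_sL^q_y$ are those of $U$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the inner product of $L^2$ in space. Constants $C$ do not depend on $\Omega$.

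Let $V=\{u\in H^1_0(Q)^3\,|\,\div u=0\}$, let $H$ be its closure in $L^2$, and let $\mathbb P$ be the orthogonal projection onto $H$. We denote the Stokes operator by $A$, and we set
$$Lu=\mathbb P(b\times u),\qquad \G(t)=e^{-t(A+\Omega L)} .$$
The operator $L$ is skew-adjoint, of norm at most $1$. The translations $U(y,s)\mapsto U(y,s+\sigma)$ define a unitary group $g_\sigma$ on $H$, which commutes with $A$ and $L$ and maps solutions to solutions. Its generator $R=\partial_s$ satisfies $\|Ru\|\le C\|u\|_{H^1}$ on $V$.

We use the following classical facts \cite{He,Te}. One has $\|u\|_{H^2}\le C(\|Au\|+\|u\|)$, and the corresponding higher order estimates hold when $\partial Q$ is smooth. (In the case (A$'$), difference quotients in $\theta$ give $Ru\in H^1_0$ and $Rp\in L^2$. The $H^2$ estimate then follows on each section from the regularity theory in convex polygons \cite{KO}.) For $u_0\in V$, there is a unique maximal strong solution
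$$u\in C([0,T^*),V)\cap L^2_{loc}([0,T^*),H^2),$$
and $\|u(t)\|_{H^1}$ is unbounded if $T^*<\infty$. Every Leray solution with the same data coincides with $u$ on $[0,T^*)$.

On a time interval $(0,T)$, which is $\R_+$ unless otherwise stated, we set
$$\|f\|_E=\|f\|_{L^\infty_tL^2}+\|\nabla f\|_{L^2_{t,x}},\qquad \|f\|_X=\|f\|_E+\|Rf\|_E,\qquad \|f\|_Y=\|f\|_{L^4_tL^\infty_sL^4_y}.$$
The energy equality gives
\begin{equation}\label{lin}
\|R^j\G f\|_E\le2\|R^jf\|,\qquad j=0,1,2 .
\end{equation}
The case (C) is left aside until Section 5. There, $\nabla$ is replaced by $\nabla_y$ in the definition of $E$, and the next lemma remains true. It is a variant of Lemma 2 of \cite{PR}.

\begin{lemma}\label{Laniso}
If $f$ vanishes on $\partial Q$, then
\begin{gather}
\|f\|^2_{L^2_sL^4_y}\le C\|f\|\,\|\nabla_yF\|,\label{lady}\\
\|f\|_{L^4_tL^2_sL^4_y}\le C\|f\|_E,\qquad\|f\|_{L^\infty_tL^\infty_sL^2_y}\le C\|f\|_X,\qquad \|f\|_{L^4_{t,x}}^2\le C\|f\|_E\|f\|_Y,\label{an1}\\
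\|f\|_Y^2\le C\|f\|_E\|f\|_X,\qquad\|f\|_Y^3\le C\|f\|^2_{L^4_{t,x}}\|f\|_X.\label{an2}
\end{gather}
\end{lemma}

\begin{proof}
Ladyzhenskaya's inequality in $\R^2$, integrated in $s$, gives \eqref{lady} and hence the first bound in \eqref{an1}. The third one follows by H\"older's inequality. On $\R$ or $\T$, we have
$$\|g\|_{L^\infty}^2\le C\|g\|_{L^2}\|g\|_{H^1},\qquad\|g\|_{L^\infty}^3\le C\|g\|_{L^4}^2\|g\|_{H^1}.$$
We apply these inequalities to $g(s)=\|F(\cdot,s)\|_{L^q_y}$, for $q=2$ and $q=4$, noting that $|g'|\le\|\partial_sF\|_{L^q_y}$. The remaining bounds follow from H\"older's inequality in time and the first bound in \eqref{an1}, applied to $f$ and $Rf$.
\end{proof}

By the trace theorem, $H^1(Q)\subset L^\infty_sL^4_y$. Thus the $Y$-norm of a strong solution on $(0,T)$ is a continuous function of $T<T^*$.

\begin{proposition}\label{Pcont}
Let $u$ be the strong solution with data $u_0\in V$. On every interval $(0,T)$ with $T<T^*$,
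\begin{equation}\label{Rest}
\|u\|_X\le2(\|u_0\|+\|Ru_0\|)\exp(C\|u\|_Y^4).
\end{equation}
If the $Y$-norm of $u$ on $(0,T^*)$ is finite, then $T^*=\infty$.
\end{proposition}

\begin{proof}
We have $\|u\|_E\le2\|u_0\|$. Since $g_\sigma u$ is also a solution, $q=(g_\sigma u-u)/\sigma$ satisfies, by \eqref{lady},
$$\frac12\frac d{dt}\|q\|^2+\|\nabla q\|^2=(q\cdot\nabla q,u)\le C\|u\|_{L^\infty_sL^4_y}\|q\|^{1/2}\|\nabla q\|^{3/2}.$$
We apply the Young and Gronwall inequalities, use $\|q(0)\|\le\|Ru_0\|$, and let $\sigma\to0$. This gives \eqref{Rest}.

Next, the Gagliardo-Nirenberg inequality in $\Sigma$ yields
$$\|u\cdot\nabla u\|^2\le C\|u\|^2_{L^\infty_sL^4_y}\|\nabla u\|\,\|u\|_{H^2}.$$
Taking the inner product of the equation with $Au$, we obtain
$$\frac d{dt}\|\nabla u\|^2\le C\Omega^2\|u_0\|^2+C\|u\|^4_{L^\infty_sL^4_y}\|\nabla u\|^2 .$$
If the $Y$-norm is finite, the $H^1$-norm therefore stays bounded on bounded intervals.
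\end{proof}

We now turn to the linear flow. Let $d=2$ or $3$. We fix a smooth function $\psi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For dyadic $k>0$, we define on $\R^d$ the operators
$$P_{\le k}=\psi(|D|/k),\qquad P_k=P_{\le k}-P_{\le k/2},\qquad P_{>k}=1-P_{\le k}.$$

\begin{lemma}\label{Ldisp}
Let $b'\in\R^d\setminus\{0\}$. Assume that $f$ and $g$ have their spectrum in $\{k/2\le|\xi|\le2k\}$ and that $\partial_tf\pm i\Omega\frac{b'\cdot D}{|D|}f=g$ for $t>0$. Then, for every $\tau\ge1$,
$$\|f\|_{L^2_tL^\infty}\le Ck^{d/2}\tau^{-1/4}\Big(\|f\|_{L^2_{t,x}}+\frac\tau\Omega\|g\|_{L^2_{t,x}}\Big).$$
\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty(1/4,4)$ be equal to $1$ on $[1/2,2]$. The Fourier transform of the measure on the unit sphere is $O(\langle x\rangle^{-1/2})$. Thus, in polar coordinates,
$$\Big|\int e^{i(x\cdot\xi+\lambda b'\cdot\xi/|\xi|)}\varphi(|\xi|)^2d\xi\Big|\le C\int_{1/4}^4\langle\rho x+\lambda b'\rangle^{-1/2}d\rho\le C\langle\lambda\rangle^{-1/2}.$$
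Indeed, if $|x|\le|\lambda b'|/8$, then $|\rho x+\lambda b'|\ge|\lambda b'|/2$. Otherwise, we use $|\rho x+\lambda b'|\ge|x|\,|\rho-\rho_0|$, where $\rho_0=-\lambda b'\cdot x/|x|^2$.

Let $I$ be an interval of length $\tau/\Omega$. By scaling and the $TT^*$ argument, a free solution with the given spectrum and of $L^2$-norm $1$ satisfies
$$\|\cdot\|^2_{L^2(I,L^\infty)}\le Ck^d\int_0^{|I|}\langle\Omega t\rangle^{-1/2}dt\le Ck^d|I|\tau^{-1/2}.$$
We choose $t_I\in I$ with $|I|\,\|f(t_I)\|^2\le\|f\|^2_{L^2(I,L^2)}$. The Duhamel formula from $t_I$ gives
$$\|f\|_{L^2(I,L^\infty)}\le Ck^{d/2}\tau^{-1/4}\big(\|f\|_{L^2(I,L^2)}+|I|\,\|g\|_{L^2(I,L^2)}\big).$$
It remains to square this and to sum over a partition of $\R_+$ into such intervals.
\end{proof}

Let $\O=Q$ if $d=3$, and $\O=\Sigma$ if $d=2$. We set $\ell=\Omega^{-1/2}$ and
$$\mathcal N=\{x\in\R^d\,|\,\mathrm{dist}(x,\partial\O)\le3\ell\}.$$
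For all our domains, the intersection of $\mathcal N$ with a ball of any radius $\rho$ has measure at most $C\ell\rho^{d-1}$. Hence the integral over $\mathcal N$ of the modulus of the kernel of $P_{\le k}$ is at most $Ck\ell$, and Schur's test gives
\begin{equation}\label{layer}
\|P_{\le k}f\|\le C(k\ell)^{1/2}\|f\|\qquad\text{if }\mathrm{supp}\,f\subset\mathcal N .
\end{equation}
Let $\chi$ be a mollification, at scale $\ell$, of the indicator function of the set of points of $\O$ at distance more than $2\ell$ from $\partial\O$. It is supported in $\O$, it equals $1$ on $\O\setminus\mathcal N$, and $|\nabla^j\chi|\le C\ell^{-j}$. We write
$$\chi\Delta f=\Delta(\chi f)-2\,\div(f\nabla\chi)+f\Delta\chi$$
and deduce from \eqref{layer} that
\begin{equation}\label{visc}
\|P_{\le k}(\chi\Delta f)\|\le C\Omega(k\ell)^{1/2}\|f\|\qquad\text{if }k\ell\le1 .
\end{equation}
Both bounds also hold for $P_k$.

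The next lemma is where the no-slip condition plays its main role. When $d=2$, the fields still have three components, $\nabla=(\partial_1,\partial_2,0)$, and the fields may depend on the parameter $s$. The $L^2$-norms then include the integration in $s$, and $L^2_tL^\infty$ stands for $L^2_{t,s}L^\infty_y$.

\begin{lemma}\label{Lfree}
Let $b'\in\R^d\setminus\{0\}$. Let $U\in L^2_{loc}(\R_+,H^1(\R^d))$ and $\Xi$ vanish outside $\O$, and assume that
$$\partial_t\Xi-\Delta\Xi-\Omega\,b'\cdot\nabla U=G_0\ \text{ in }\O,\qquad\curl U=\Xi+G_1,\quad\div U=G_2\ \text{ in }\R^d.$$
Let $k\ell\le1$ and $(k\ell)^{1/2}\le\delta\le2$. Assume that, with all the norms taken in $L^2_{t,x}$,
$$\|\nabla U\|+\|\Xi\|\le M,\qquad\Omega^{-1}\|P_k(\chi G_0)\|+\|P_kG_1\|+\|P_kG_2\|\le\delta M .$$
Then
$$\|P_kU\|_{L^2_tL^\infty}\le Ck^{d/2-1}\delta^{1/4}M .$$
\end{lemma}

\begin{proof}
Let $\mathcal K=\curl(-\Delta)^{-1}$ and $W=\mathcal KP_k(\chi\Xi)$. Since $U=\mathcal K\,\curl U-\nabla(-\Delta)^{-1}\div U$, we have
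$$P_kU-W=\mathcal KP_k\big((1-\chi)\Xi+G_1\big)-\nabla(-\Delta)^{-1}P_kG_2 .$$
The field $(1-\chi)\Xi$ is supported in $\mathcal N$. Thus, by \eqref{layer},
\begin{equation}\label{UW}
\|P_kU-W\|_{L^2_{t,x}}\le Ck^{-1}\delta M,\qquad\|W\|_{L^2_{t,x}}\le Ck^{-1}M .
\end{equation}
After multiplication by $\chi$, the equation for $\Xi$ holds in the whole space. It gives
$$\partial_tW-\Omega\,\mathcal K(b'\cdot\nabla)W=\mathcal Kg,$$
where
$$g=P_k(\chi\Delta\Xi)+P_k(\chi G_0)-\Omega P_k\big((1-\chi)b'\cdot\nabla U\big)+\Omega\,b'\cdot\nabla(P_kU-W).$$
By \eqref{layer}, \eqref{visc} and \eqref{UW}, $\|\mathcal Kg\|_{L^2_{t,x}}\le Ck^{-1}\Omega\delta M$.

A divergence-free field is the sum of two orthogonal parts, on which $\curl=\pm|D|$. On these parts, $\mathcal K(b'\cdot\nabla)=\pm ib'\cdot D/|D|$. We apply Lemma \ref{Ldisp} to each of them, with $\tau=2/\delta$ (for each fixed $s$ if $d=2$, before integrating in $s$). We get
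$$\|W\|_{L^2_tL^\infty}\le Ck^{d/2-1}\delta^{1/4}M .$$
The difference $P_kU-W$ is bounded by \eqref{UW} and Bernstein's inequality.
\end{proof}

From now on, the operators $P$ act in the variable $y\in\R^2$. Their analogues in $x\in\R^3$ are denoted by $\Pi$.

\begin{proposition}\label{Plow}
Let $Q$ be of type (A), (A$'$) or (B). Let $v=\G v_0$, where $v_0\in H$ satisfies
$$\|v_0\|+\|Rv_0\|\le M,\qquad\|R^2v_0\|\le\Omega^{1/2}M,$$
and denote the components of $v$ by $U$. If $N$ is dyadic and $\frac12\Omega^{1/18}<N\le\Omega^{1/2}$, then
$$\|v\|_{L^4_{t,x}}^2\le C\big(\Omega^{-1/72}+(N\ell)^{1/8}\big)M^2+CM\|P_{>N}U\|_{L^4_tL^2_sL^4_y}.$$
\end{proposition}

\begin{proof}
We extend $v$ by zero. Since $v\in H^1_0$, the vorticity $\zeta=\curl v$ belongs to $L^2(\R_+\times\R^3)$ and vanishes outside $Q$. In $Q$, it satisfies
\begin{equation}\label{vort}
\partial_t\zeta-\Delta\zeta-\Omega\,b\cdot\nabla v=0 .
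\end{equation}
Let $N_1\le N$ and $N_0$ be the largest dyadic numbers not exceeding $\Omega^{1/18}$ and $\Omega^{5/72}$ respectively.

We first apply Lemma \ref{Lfree} with $d=3$, $G_0=G_1=G_2=0$ and $\delta=(k\ell)^{1/2}$. Summing over $k\le N_0$, we obtain
\begin{equation}\label{low}
\|\Pi_{\le N_0}v\|_{L^2_tL^\infty}\le CN_0^{5/8}\Omega^{-1/16}M\le C\Omega^{-1/72}M .
\end{equation}

We next apply it with $d=2$, to $U$ and to the components $\Xi$ of $\zeta$, for $1\le k\le\ell^{-1}$ and
$$\delta=(k\ell)^{1/2}+k^{-1}.$$
Let us check the hypotheses. The terms $G_1$ and $G_2$ are linear combinations of the components of $RU$ in the case (B), and of those of $U/r$ and $RU/r$ in the other cases. By \eqref{lin}, and by the Poincar\'e inequality in the latter cases, $\|\nabla_yG_i\|_{L^2_{t,x}}\le CM$. Hence
$$\|P_kG_i\|_{L^2_{t,x}}\le Ck^{-1}M,\qquad i=1,2 .$$
In the case (B), we write $b=(b',b_3)$, where $b'\neq0$, and \eqref{vort} gives
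$$G_0=R^2\Xi+\Omega b_3RU .$$
In the other cases, $b'=(1,0)$ and, for two constant matrices $J_0$ and $J_1$,
$$G_0=r^{-1}\partial_r\Xi+r^{-2}(R^2\Xi+J_1R\Xi+J_0\Xi).$$
By \eqref{lin}, the terms $R^j\Xi$ contribute at most $C\Omega^{1/2}M\le C\Omega\delta M$ to $\|P_k(\chi G_0)\|_{L^2_{t,x}}$. The same is true of
$$\chi r^{-1}\partial_r\Xi=\partial_r(\chi r^{-1}\Xi)-\partial_r(\chi r^{-1})\Xi .$$
Finally, writing $\chi RU=RU-(1-\chi)RU$ and using \eqref{layer}, we see that $\|P_k(\chi RU)\|_{L^2_{t,x}}\le C\delta M$. The lemma thus applies, and
\begin{equation}\label{mid}
\sum_{N_1<k\le N}\|P_kU\|_{L^2_{t,s}L^\infty_y}\le C\big(N_1^{-1/4}+(N\ell)^{1/8}\big)M .
\end{equation}

Let $U^a$ and $U^b$ be the components of the restrictions to $Q$ of $\Pi_{\le N_0}v$ and $\Pi_{>N_0}v$. We have
\begin{equation}\label{split}
U=P_{\le N_1}U^a+P_{\le N_1}U^b+\sum_{N_1<k\le N}P_kU+P_{>N}U .
\end{equation}
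The first term is bounded in $L^2_tL^\infty$ by \eqref{low}. By Bernstein's inequality, the second one satisfies
$$\|P_{\le N_1}U^b\|_{L^2_{t,s}L^\infty_y}\le CN_1\|U^b\|_{L^2_{t,x}}\le CN_1N_0^{-1}M\le C\Omega^{-1/72}M .$$
We now multiply \eqref{split} by $|U|$ and take the norm in $L^2_{t,x}$. We estimate the factor $|U|$ in $L^\infty_tL^2$ for the first term, in $L^\infty_tL^\infty_sL^2_y$ for the second and the third, and in $Y$ for the last. By \eqref{lin} and Lemma \ref{Laniso}, these three norms are at most $CM$. Together with \eqref{mid}, this proves the proposition.
\end{proof}

The last auxiliary result limits the growth of the tangential frequencies.

\begin{lemma}\label{Ltan}
Let $Q$ be of type (A) or (B). Let $Z(y)$ be a smooth vector field on $\R^2$, bounded with all its derivatives and tangent to $\partial\Sigma$. Let $v=\G v_0$, with components $U$, where $\|v_0\|_{H^1}\le M$ and $\|Av_0\|\le\Omega M$. Then
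$$\sup_{t\ge0}\|Z\cdot\nabla_yU(t)\|\le C\Omega^{1/3}M .$$
\end{lemma}

\begin{proof}
We regard $Z$ as a vector field on $Q$, with zero component in the direction $s$, and we set
$$\Z f=Z\cdot\nabla f-f\cdot\nabla Z+(\div Z)f .$$
If $\div f=0$, then $\Z f=\curl(f\times Z)$. Since $Z$ is tangent to $\partial Q$, the operator $\Z$ maps $V\cap H^2$ into $V$, and $\Z+\Z^*$ is the multiplication by a bounded matrix.

The semigroup $\G$ is analytic, so $v(t)$ belongs to every $H^j$ for $t>0$. It is also contractive, so
$$\|\partial_tv(t)\|\le\|(A+\Omega L)v_0\|\le2\Omega M .$$
Let $h=\Z v$. We test the equation with $-\Z h\in V$ and integrate by parts along $Z$, which produces no boundary term. We have
\begin{align*}
-(\partial_tv,\Z h)&=\tfrac12\tfrac d{dt}\|h\|^2+O(\|\partial_tv\|\,\|h\|),\\
-(b\times v,\Z h)&=(b\times h,h)+O(\|v\|\,\|h\|),\\
-(\nabla v,\nabla\Z h)&=\|\nabla h\|^2+O(\|v\|_{H^1}\|h\|_{H^1}).
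\end{align*}
As $(b\times h,h)=0$ and $\|h\|\le C\|v\|_{H^1}$, we obtain
$$\frac d{dt}\|h\|^2+\|h\|_{H^1}^2\le C\Omega M\|h\|+CM^2+C\|\nabla v\|^2 .$$
Moreover, $\|h\|^2=(v,\Z^*h)\le CM\|h\|_{H^1}$. By Young's inequality, $e=\|h\|^2$ thus satisfies, for some $c>0$,
$$e'+cM^{-2}e^2\le C\Omega^{4/3}M^2+C\|\nabla v\|^2 .$$
Hence $e'\le C\|\nabla v\|^2$ whenever $e\ge C'\Omega^{2/3}M^2$, for a suitable constant $C'$. Since $e(0)\le CM^2$ and $\int_0^\infty\|\nabla v\|^2\le M^2$, we conclude that $e\le C\Omega^{2/3}M^2$. Finally, $\|Z\cdot\nabla_yU\|\le C(\|h\|+\|v\|)$.
\end{proof}

\section{Global existence results for small linear flows}

We first show that only the linear flow needs to be small.

\begin{theorem}\label{Tsmall}
Let $Q$ be of type (A), (A$'$) or (B). There exists $c_0>0$, independent of $\Omega$, with the following property. If $u_0\in V$ and
\begin{equation}\label{small}
M_0\,\|\G u_0\|^2_{L^4(\R_+\times Q)}\le c_0,\qquad\text{where }M_0=\|u_0\|+\|Ru_0\|,
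\end{equation}
then the strong solution $u$ of $(NS_\Omega)$ is global. Moreover,
$$\|u\|_X\le CM_0,\qquad\|u\|_{L^4_{t,x}}\le C\|\G u_0\|_{L^4_{t,x}} .$$
\end{theorem}

\begin{proof}
Let $v=\G u_0$ and $w=u-v$. By \eqref{lin} and \eqref{an2}, $\|v\|_Y^3\le Cc_0$. Thus $\|v\|_Y\le1/4$ if $c_0$ is small. We have $w(0)=0$ and, by \eqref{lady},
\begin{align*}
\frac12\frac d{dt}\|w\|^2+\|\nabla w\|^2&=\big((v+w)\cdot\nabla w,v\big)\\
&\le\|v\|_{L^4}^2\|\nabla w\|+C\|v\|_{L^\infty_sL^4_y}\|w\|^{1/2}\|\nabla w\|^{3/2}.
\end{align*}
The Young and Gronwall inequalities give, on $(0,T^*)$,
\begin{equation}\label{wE}
\|w\|_E\le C\|v\|^2_{L^4(\R_+\times Q)} .
\end{equation}
Let $T<T^*$ be such that $\|u\|_Y\le1$ on $(0,T)$. On this interval, \eqref{Rest} and \eqref{lin} imply that $\|w\|_X\le CM_0$. By \eqref{an2}, \eqref{wE} and \eqref{small},
$$\|w\|_Y^2\le C\|w\|_E\|w\|_X\le Cc_0 .$$
If $c_0$ is small, it follows that $\|u\|_Y\le1/2$ on $(0,T)$. By continuity, this bound holds on $(0,T^*)$. Proposition \ref{Pcont} then shows that $T^*=\infty$ and that $\|u\|_X\le CM_0$. The last estimate follows from $\|w\|_{L^4_{t,x}}^2\le C\|w\|_E\|w\|_Y$ and \eqref{wE}.
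\end{proof}

\begin{remark}
By Lemma \ref{Laniso}, the left-hand side of \eqref{small} is at most $C(\|u_0\|M_0)^{3/2}$. The solution is therefore global for every $\Omega$ if $\|u_0\|M_0$ is small. This is the analogue of Theorem 2 of \cite{PR}.
\end{remark}

\section{The case of general initial data}

We now remove every restriction on the size of the data.

\begin{theorem}\label{Tsmooth}
Let $Q$ be of type (A) or (B). There exists a constant $C$, depending only on $Q$ and $b$, such that, if $u_0\in V$ and
$$\Omega\ge C\,(1+\|u_0\|_{H^1})^{216},$$
then $(NS_\Omega)$ has a global strong solution $u$. It is the only Leray solution with data $u_0$, and
$$\|u\|_X\le C\|u_0\|_{H^1},\qquad\|u\|_{L^4(\R_+\times Q)}\le C\Omega^{-1/144}\|u_0\|_{H^1}.$$
\end{theorem}

\begin{proof}
Let $M=\|u_0\|_{H^1}$. We have $M_0\le CM$ and $216=3\times72$. By Theorem \ref{Tsmall}, it is thus enough to prove that, for every $\Omega\ge1$,
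\begin{equation}\label{goal}
\|\G u_0\|_{L^4_{t,x}}^2\le C\Omega^{-1/72}M^2 .
\end{equation}

We first regularize the data. Let $v_0=(1+A/\Omega)^{-1}u_0$. Since $R$ commutes with $A$, the spectral theorem gives
$$\|u_0-v_0\|\le\Omega^{-1/2}M,\qquad\|v_0\|_{H^1}\le M,\qquad\|Av_0\|\le\Omega M,$$
$$\|R^2v_0\|\le C\|Rv_0\|_{H^1}\le C\Omega^{1/2}M .$$
By \eqref{lin}, \eqref{an1} and \eqref{an2},
$$\|\G(u_0-v_0)\|^2_{L^4_{t,x}}\le C\Omega^{-1/2}M^2 .$$
It remains to estimate $v=\G v_0$, to which both Proposition \ref{Plow} and Lemma \ref{Ltan} apply. We denote its components by $U$.

We choose two vector fields as in Lemma \ref{Ltan}. If $\Sigma$ is a strip or a half-plane, $Z_1$ is a constant unit vector parallel to the boundary and $Z_2=0$. If $\partial\Sigma$ is compact, $Z_1$ is a compactly supported extension of the unit tangent vector, and $Z_2=\vartheta\partial_1$. Here $\vartheta$ vanishes near $\partial\Sigma$, and it equals $1$ outside a compact set on which $Z_1\neq0$. For $f\in H^1(\R^2)$, we set
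$$\|f\|_Z=\|f\|+\|Z_1\cdot\nabla f\|+\|Z_2\cdot\nabla f\| .$$
We claim that
\begin{equation}\label{tanlady}
\|f\|^4_{L^4(\R^2)}\le C\|f\|^2\,\|f\|_{H^1}\|f\|_Z .
\end{equation}
Indeed, there is a finite partition of unity such that, on the support of each piece, one of the two fields is a coordinate field in a suitable chart. We then apply to each piece the elementary inequality $\|f\|_{L^4}^4\le4\|f\|^2\|\partial_1f\|\,\|\partial_2f\|$.

Let $N\ge1$. By Friedrichs' commutator lemma, $\|P_{>N}f\|_Z\le C\|f\|_Z$. We also have
$$\|P_{>N}f\|^2\le CN^{-1}\|f\|\,\|\nabla f\|,\qquad\|P_{>N}f\|_{H^1}\le C\|\nabla f\| .$$
Thus \eqref{tanlady} gives
$$\|P_{>N}f\|^4_{L^4}\le CN^{-1}\|f\|\,\|f\|_Z\|\nabla f\|^2 .$$
We apply this to $U(t,\cdot,s)$, take the square root, and integrate in $s$ by H\"older's inequality. We then square and integrate in $t$. By Lemma \ref{Ltan} and \eqref{lin}, we get
$$\|P_{>N}U\|^4_{L^4_tL^2_sL^4_y}\le CN^{-1}\Omega^{1/3}M^4 .$$
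Proposition \ref{Plow} now yields
$$\|v\|^2_{L^4_{t,x}}\le C\Big(\Omega^{-1/72}+\big(N\Omega^{-1/2}\big)^{1/8}+\big(N^{-1}\Omega^{1/3}\big)^{1/4}\Big)M^2 .$$
We take for $N$ the largest dyadic number not exceeding $\Omega^{7/18}$. Each of the three terms is then $O(\Omega^{-1/72})$. This proves \eqref{goal} and the theorem.
\end{proof}

\begin{remark}
In the case (A), the domain does not move in the laboratory frame. The theorem is then a statement about the usual Navier-Stokes equations: every perturbation of a rigid rotation gives a global regular solution, provided that the wall turns fast enough. We have not tried to optimize the exponent $216$. Our proof stops at the axis, where $dx$ and $dy\,ds$ cease to be equivalent.
\end{remark}

\section{The case of vertical walls}

Lemma \ref{Ltan} cannot be used in the two remaining cases. In the case (A$'$), the tangent fields vanish at the corners. In the case (C), we have $b'=0$, so that Lemma \ref{Lfree} does not apply either. We use instead the fact that $L$ has a basis of eigenfunctions.

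In the case (C), we consider the system $(NS_{\Omega,\nu})$ obtained by replacing $\Delta$ by $\Delta_y+\nu\partial_3^2$, with $0\le\nu\le1$. We denote the corresponding linear flow by $\G^\nu$. On the fields proportional to $e^{inx_3}$, we have $\G^\nu(t)=e^{-\nu n^2t}\G^0(t)$. The bound \eqref{lin} holds for $\G^\nu$, with $\nabla_y$ in the definition of $E$. We complexify $H$.

\begin{lemma}\label{Leig}
Let $Q$ be of type (A$'$) or (C).

1) The space $H$ has an orthonormal basis of fields $\phi$ such that $L\phi=i\omega\phi$ and $R\phi=in\phi$, where $|\omega|\le1$ and $n\in\mathbb Z$. In the case (C), $\omega=0$ if and only if $n=0$.

2) Let $\phi$ be such a field. Let $v=\G\phi$, or $v=\G^0\phi$ in the case (C), with components $U$. Fix $\varepsilon\in(0,1)$, and let $N$ be the largest dyadic number not exceeding $\varepsilon\Omega^{1/2}$. Then, as $\Omega\to\infty$,
\begin{equation}\label{eig}
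\|v(\cdot+1/\Omega)-e^{-i\omega}v\|_E\to0,\qquad\|P_{>N}U\|_{L^4_tL^2_sL^4_y}\to0 .
\end{equation}
\end{lemma}

\begin{proof}
1) In the case (C), $L$ preserves each vertical Fourier mode. If $f\in H$ does not depend on $x_3$, then $e_3\times f$ is, up to a sign, the gradient of the stream function of $(f_1,f_2)$. Hence $Lf=0$. On a mode $n\ne0$, the field $Lf$ is divergence-free and tangent to the boundary, and $\curl Lf=-inf$. Thus $L$ is injective there and takes its values in $H^1$, so it is compact. The spectral theorem applies.

The tank (A$'$) is a vertical cylinder over a plane annulus. We reflect $(f_1,f_2)$ evenly and $f_3$ oddly in $x_3$. This identifies $H$ with a subspace of the space for a periodic cylinder, and this subspace is invariant under $L$. So $L$ again has pure point spectrum. Its eigenspaces are invariant under $g_\sigma$, and they split into azimuthal modes.

2) In the case (C), we replace $A$ by $A-n^2$ on the mode under consideration. The operator $L$ is bounded and $e^{-\sigma A/\Omega}$ tends strongly to the identity. By the Duhamel formula,
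$$r_\sigma=e^{-\sigma(L+A/\Omega)}\phi-e^{-i\omega\sigma}\phi$$
tends to $0$ in $H$, locally uniformly in $\sigma\ge0$. The field $v(\cdot+\sigma/\Omega)-e^{-i\omega\sigma}v$ is the linear solution with data $r_\sigma$. This gives the first limit.

Now fix $\tau>0$. For each $t$, the bound \eqref{lin} provides $\sigma\in[0,\tau]$ such that $\|\nabla_yU(t+\sigma/\Omega)\|^2\le C\Omega/\tau$. Therefore
$$\|P_{>N}U(t)\|\le CN^{-1}(\Omega/\tau)^{1/2}+C\sup_{\sigma\le\tau}\|r_\sigma\| .$$
Letting $\Omega\to\infty$ and then $\tau\to\infty$, we see that $\sup_t\|P_{>N}U(t)\|\to0$. The second limit follows from Ladyzhenskaya's inequality and \eqref{lin}.
\end{proof}

\begin{proposition}\label{Peig}
Let $\mathcal F$ be a relatively compact subset of $H$ on which $\|Rf\|$ is bounded. In the case (A$'$),
$$\lim_{\Omega\to\infty}\ \sup_{f\in\mathcal F}\|\G f\|_Y=0 .$$
In the case (C), the same holds for $\G^\nu$, uniformly in $\nu\in[0,1]$, if the elements of $\mathcal F$ have zero mean in $x_3$.
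\end{proposition}

\begin{proof}
Let $\pi_J$ be the projection onto the first $J$ elements of the basis of Lemma \ref{Leig}. It commutes with $R$. By \eqref{an2} and \eqref{lin}, the $Y$-norm of the linear flow of $f-\pi_Jf$ is at most $C\|f-\pi_Jf\|^{1/2}$. This tends to $0$ as $J\to\infty$, uniformly on $\mathcal F$ and in $\Omega$ and $\nu$. It is thus enough to treat one element $\phi$ of the basis. By \eqref{an2}, we only have to show that $\|v\|_{L^4_{t,x}}\to0$, where $v$ is as in Lemma \ref{Leig}. The constants below may depend on $\phi$.

In the case (A$'$), Proposition \ref{Plow} and \eqref{eig} give $\limsup\|v\|^2_{L^4_{t,x}}\le C\varepsilon^{1/8}$. Since $\varepsilon$ is arbitrary, this case is proved.

In the case (C), we have $n\ne0$ and $\omega\neq0$. We drop the factor $e^{inx_3}$ from the components $U$ and $\Xi$ of $v$ and $\curl v$. By the Poincar\'e inequality, $U$ and $\Xi$ are bounded in $L^2_{t,y}$. As $v$ is divergence-free,
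$$inU=\Lambda\Xi\quad\text{in }\R^2,$$
where $\Lambda$ is the Fourier multiplier with symbol
$$\Lambda(\xi)a=-\frac{n}{n^2+|\xi|^2}\,(\xi,n)\times a .$$
This matrix is skew-symmetric, with eigenvalues $0$ and $\pm in(n^2+|\xi|^2)^{-1/2}$. In $\Sigma$, we have $\partial_t\Xi-\Delta_y\Xi=in\Omega U$. Hence $W=P_{\le N}(\chi\Xi)$ satisfies
$$\partial_tW-\Omega\Lambda W=P_{\le N}(\chi\Delta_y\Xi)+\Omega\Lambda P_{\le N}((1-\chi)\Xi)-in\Omega P_{\le N}((1-\chi)U).$$
By \eqref{layer} and \eqref{visc}, the right-hand side is $O(\Omega\varepsilon^{1/2})$ in $L^2_{t,y}$. The Duhamel formula gives
$$\|W(\cdot+1/\Omega)-e^\Lambda W\|_{L^2_{t,y}}\le C\varepsilon^{1/2}.$$
Comparing this with the first limit in \eqref{eig}, we obtain
$$\limsup_{\Omega\to\infty}\|(e^\Lambda-e^{-i\omega})W\|_{L^2_{t,y}}\le C\varepsilon^{1/2}.$$

Let $0<\eta<1$, and let $\mathcal A_\eta$ be the $\eta$-neighbourhood of the circle $|\xi|=|n|(\omega^{-2}-1)^{1/2}$. Since $0<|\omega|\le1$, the normal matrix $e^{\Lambda(\xi)}-e^{-i\omega}$ has an inverse bounded by a constant $C_\eta$ outside $\mathcal A_\eta$. The set $\mathcal A_\eta$ has area at most $C\eta$, and $|\widehat W(t,\xi)|\le C\|\Xi(t)\|$ because $\Sigma$ is bounded. Thus
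$$\limsup_{\Omega\to\infty}\|W\|_{L^2_{t,y}}\le C\eta^{1/2}+C_\eta\varepsilon^{1/2}.$$
By \eqref{layer}, the same bound holds for $P_{\le N}\Xi$, and so for $\nabla_yP_{\le N}U$. Ladyzhenskaya's inequality and the second limit in \eqref{eig} now give
$$\limsup_{\Omega\to\infty}\|U\|^2_{L^4_{t,y}}\le C\eta^{1/2}+C_\eta\varepsilon^{1/2}.$$
We let $\varepsilon\to0$ and then $\eta\to0$.
\end{proof}

\begin{theorem}\label{Ttank}
Let $Q$ be the annular tank (A$'$). For every $M>0$, there exists $\Omega_0$ such that, if $\Omega\ge\Omega_0$, $u_0\in V$ and $\|u_0\|_{H^1}\le M$, then the strong solution of $(NS_\Omega)$ is global.
\end{theorem}

\begin{proof}
The ball of radius $M$ in $V$ is relatively compact in $H$, and $\|f\|_{L^4_{t,x}}\le C\|f\|_Y$ since $s\in\T$. By Proposition \ref{Peig}, the condition \eqref{small} holds on this ball for $\Omega$ large.
\end{proof}

In the case (C), the vertical mean $\bar u_0$ of the data is not affected by the rotation. We denote by $\bar u$ the solution of the two-dimensional Navier-Stokes equations in $\Sigma$, with three components and with data $\bar u_0$. Since $L\bar u=0$, it solves $(NS_{\Omega,\nu})$ for all $\Omega$ and $\nu$.

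\begin{theorem}\label{Tcyl}
Let $Q$ be of type (C), and let $u_0\in H$ with $\partial_3u_0\in L^2$. There exists $\Omega_0$ such that, for all $\Omega\ge\Omega_0$ and all $\nu\in[0,1]$, the system $(NS_{\Omega,\nu})$ has a unique global solution such that
$$u,\ \partial_3u\in L^\infty(\R_+,L^2(Q))\cap L^2(\R_+\times\T,H^1_0(\Sigma)).$$
Moreover, $u\to\bar u$ in $L^4(\R_+\times Q)$ as $\Omega\to\infty$, uniformly in $\nu$.
\end{theorem}

\begin{proof}
As in \cite{PR}, we first add some vertical viscosity and regularize the data. Let
$$u_0^j=(1+A/j)^{-1}u_0\in V,\qquad\nu_j=\max(\nu,1/j).$$
The norms $\|u_0^j\|$ and $\|Ru_0^j\|$ are at most those of $u_0$, and $u_0^j\to u_0$ in $H$. By Proposition \ref{Peig},
$$\eta(\Omega)=\sup_{j,\nu}\|\G^{\nu_j}(u_0^j-\bar u_0^j)\|_Y\longrightarrow0\qquad\text{as }\Omega\to\infty .$$
We drop the index $j$. Let $u$ be the strong solution, which is smooth for $0<t<T^*$. We set $v=\G^\nu(u_0-\bar u_0)$ and $w=u-\bar u-v$. Below, $C_1$ denotes various constants which depend only on $Q$ and on the norms $\|u_0\|$ and $\|Ru_0\|$ of the original data.

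We write $u=(u_h,u_3)$. Since $Ru_3=-\mathrm{div}_yu_h$,
$$(Ru\cdot\nabla u,Ru)=(Ru_h\cdot\nabla_yu,Ru)-(\mathrm{div}_yu_h,|Ru|^2).$$
After an integration by parts in $y$, both terms are bounded by $C\int|u|\,|Ru|\,|\nabla_yRu|$. By \eqref{lady},
$$\frac d{dt}\|Ru\|^2+\|\nabla_yRu\|^2\le C\|u\|^4_{L^\infty_sL^4_y}\|Ru\|^2 .$$
Thus \eqref{Rest} holds with a constant independent of $\nu$. The continuation criterion of Proposition \ref{Pcont} also holds for each $\nu>0$, with the same proof.

By Lemma \ref{Laniso}, the $Y$-norm of $\bar u$ on $\R_+$ is bounded by a number $K$ which depends only on $Q$ and $\|u_0\|$. Consider an interval $(0,T)$ on which $\|u\|_Y\le K+1$. There, the $X$-norms of $u$, $\bar u$, $v$ and $w$ are at most $C_1$. By the Poincar\'e inequality applied to $Rw$, we also have $\|\nabla w\|_{L^2_{t,x}}\le C_1$. Now
$$u\cdot\nabla u-\bar u\cdot\nabla\bar u=u\cdot\nabla w+u\cdot\nabla v+(v+w)_h\cdot\nabla_y\bar u ,$$
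and $(u\cdot\nabla v,w)=-(u\cdot\nabla w,v)$. Therefore
\begin{align*}
\frac12\frac d{dt}\|w\|^2+\|\nabla_yw\|^2\le{}&C\|\nabla_y\bar u\|\,\|w\|\,\|\nabla_yw\|\\
&+C\|v\|_{L^\infty_sL^4_y}\big(\|\nabla_y\bar u\|\,\|w\|_{L^2_sL^4_y}+\|u\|_{L^2_sL^4_y}\|\nabla w\|\big).
\end{align*}
The time integral of the second line is at most $C_1\eta$. Gronwall's lemma gives $\|w\|_E^2\le C_1\eta$, and \eqref{an2} then yields
\begin{equation}\label{conv}
\|u-\bar u\|_Y\le\eta+C_1\eta^{1/4}.
\end{equation}
For $\Omega\ge\Omega_0$, the right-hand side is at most $1/2$. By continuity, $\|u\|_Y\le K+1/2$ on $(0,T^*)$. Hence $T^*=\infty$, $\|u\|_X\le C_1$, and \eqref{conv} holds on $\R_+$, uniformly in $j$ and $\nu$.

We pass to the limit as in Proposition 1 of \cite{PR}. Let $q$ be the difference of two solutions with finite $X$-norms, one of which is $u$. The Coriolis term drops out of the energy estimate for $q$. Since $Rq_3=-\mathrm{div}_yq_h$, we have $\|q_3\|^2_{L^\infty_sL^2_y}\le C\|q\|\,\|\nabla_yq\|$, and so
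\begin{align*}
|(q\cdot\nabla u,q)|&\le\|\nabla_yu\|_{L^\infty_sL^2_y}\|q\|^2_{L^2_sL^4_y}+\|q_3\|_{L^\infty_sL^2_y}\|Ru\|_{L^2_sL^4_y}\|q\|_{L^2_sL^4_y}\\
&\le C(\|\nabla_yu\|+\|\nabla_yRu\|)\,\|q\|\,\|\nabla_yq\| .
\end{align*}
The difference of the viscosities contributes $|\nu_i-\nu_j|\,\|Ru\|\,\|Rq\|$, whose time integral is at most $C_1|\nu_i-\nu_j|$. By Gronwall's lemma,
$$\|u^i-u^j\|_E^2\le C_1\big(\|u_0^i-u_0^j\|^2+|\nu_i-\nu_j|\big).$$
Thus $u^j$ converges in $E$ and, by \eqref{an2}, in $Y$. The same is true of $\bar u^j$. The limit $u$ is a solution in the stated class, and it satisfies \eqref{conv}.

For any solution in this class, the products $u\otimes u$ and $R(u_3u)$ belong to $L^2_{t,x}$. The energy estimate for the difference of two such solutions is therefore justified, and it gives the uniqueness.
\end{proof}

\begin{remark}
The reflection used in the proof of Lemma \ref{Leig} preserves $(NS_{\Omega,\nu})$. By uniqueness, Theorem \ref{Tcyl} thus applies to a closed cylinder with a no-slip lateral wall and impermeable lids, which are stress-free when $\nu>0$. The height of the cylinder can be changed by scaling. For $\nu=0$, this is the system of Paicu and Raugel with the Coriolis force added. Their global results require a smallness condition on the data, which fast rotation removes.
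\end{remark}

\end{document}
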